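\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage{enumitem}
\setenumerate{label=(\roman*),topsep=1pt,itemsep=1pt}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\ID}{\mathbb{D}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sX}{\mathcal{X}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Algebraic cycles and families over $\IP^1$ with two singular fibres}
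\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that parallel transport in the rational cohomology of a smooth projective family over $\IC$ or $\IC^\times$ is induced by algebraic cycles. Nothing is assumed about the fibres or about how they degenerate. So the homological motive of the fibres is constant, and Grothendieck's variational Hodge conjecture holds for these families. The same is true over affine spaces, tori, and every base that is chain connected by images of $\IC^\times$.

The cycles come from virtual classes of spaces of sections. To show that they are invertible, we prove a base point free theorem in the fixed point Floer cohomology of an arbitrary semistable degeneration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of Results}

Varieties are complex, and cohomology has rational coefficients unless we say otherwise. For smooth projective $Y$ and $Y'$, a linear map $H^*(Y)\to H^*(Y')$ is \emph{algebraic} if it is induced by a rational algebraic cycle on $Y\times Y'$. Call a smooth connected variety \emph{$\IC^\times$-connected} if two general points are joined by a chain of images of morphisms from $\IC^\times$. The basic examples are $\IC$ and $\IC^\times$. Others are the smooth varieties with a dense open torus and the homogeneous spaces of connected linear algebraic groups. Our main result is the following.

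\begin{thm}\label{thm:main}
If $\sX\to B$ is a smooth projective morphism and $B$ is $\IC^\times$-connected, then parallel transport $H^*(\sX_s)\to H^*(\sX_t)$ along every path in $B$ is algebraic.
\end{thm}

\begin{cor}\label{cor:main}
For such a family:
\begin{enumerate}
\item The variational Hodge conjecture holds. That is, a flat family of cohomology classes that is algebraic on one fibre is algebraic on all fibres.
\item All fibres have isomorphic homological motives. Two fibres with Kimura finite Chow motives have isomorphic Chow motives.
\item If one fibre satisfies the Hodge conjecture, or the Lefschetz standard conjecture, then all fibres do.
\end{enumerate}
\end{cor}

We deduce Theorem \ref{thm:main} from a statement about sections. Given $\pi:X\to\IP^1$, write $i_t:X_t\to X$ for the inclusion of a fibre. A \emph{section class} is a class $\beta\in H_2(X;\IZ)$ of degree one over $\IP^1$. Let $G_\beta$ be the push-forward to $X\times X$ of the virtual class of $\overline{M}_{0,2}(X,\beta)$. It is an algebraic cycle, and it acts on $H^*(X)$.

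\begin{thm}\label{thm:sections}
Let $\pi:X\to\IP^1$ be a surjective morphism of smooth projective varieties with connected fibres. Suppose that $\pi$ is smooth over $\IC^\times$ and that $X_0$ and $X_\infty$ are reduced simple normal crossings divisors. There is a rational linear combination $G$ of the cycles $G_\beta$ of section classes such that
\[ i_t^*\circ G\circ i_{s*}:H^*(X_s)\to H^*(X_t) \]
is an isomorphism for all $s,t\in\IC^\times$.
\end{thm}

This in turn comes from a local result. Below, $HF$ is fixed point Floer cohomology over the Novikov field, with its pair-of-pants product.

\begin{thm}\label{thm:local}
Let $\pi:X\to\ID$ be a proper holomorphic map with connected fibres from a K\"ahler manifold to a disk. Suppose that $\pi^{-1}(0)$ is a reduced simple normal crossings divisor with $N$ components. For a suitable representative $\phi$ of the symplectic monodromy, there are weighted counts of sections $s_1,\dots,s_N\in HF(\phi)$ with the following property. If $l\in\IZ$ and $a\in HF(\phi^l)$ is annihilated by a power of each $s_j$, then $a^N=0$.
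\end{thm}

\begin{rem}
Our starting point is Pieloch's paper \cite{Pie}. The variation of Hodge structures of a smooth projective family over $\IC$ or $\IC^\times$ is constant on a finite cover, and \cite{Pie} is motivated by the expectation that algebraic cycles account for this. It proves that $X$ is uniruled and has sections if there is one singular fibre. For two singular fibres, it obtains unirulings and genus zero multisections under a hypothesis on $c_1$. Theorem \ref{thm:main} confirms the expectation for the whole cohomology of the fibres. Applying Theorem \ref{thm:sections} to the class of a point also removes the hypothesis on $c_1$, see Remark \ref{rem:uniruled}.
\end{rem}

\begin{rem}
The variational Hodge conjecture was posed in \cite{Gro}. It follows from the standard conjectures \cite{And}, and it holds for semiregular cycles \cite{Blo}. Canonically polarized families over $\IC^\times$ are isotrivial \cite{VZ}, so Theorem \ref{thm:main} is known for them. Arbitrary families need not be isotrivial.

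When $\pi$ has no singular fibre, Theorem \ref{thm:sections} is the invertibility theorem of Seidel \cite{Sei97} and McDuff \cite{McD}. See \cite{BPX} for its use in splitting the cohomology of smooth families over compact bases. Their inverse comes from reversing the orientation of the base, which destroys the symplectic structure at a critical point of $\pi$. Our argument constructs no inverse fibration.
\end{rem}

\begin{rem}
Theorem \ref{thm:main} fails over $\IP^1\smallsetminus\{0,1,\infty\}$, as the Legendre family shows. We do not know whether it holds over an elliptic curve, or whether Kimura finiteness can be dropped from Corollary \ref{cor:main}.
\end{rem}

\subsection{Sketch of proof}

\emph{From sections to cycles}: The operator in Theorem \ref{thm:sections} is parallel transport followed by the algebraic automorphism $i_t^*Gi_{t*}$. The inverse of an algebraic automorphism is algebraic, by the Cayley--Hamilton argument of Lieberman and Kleiman \cite{Kle}. With semistable reduction, this gives Theorem \ref{thm:main}.

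\emph{Cutting the base in two}: Let $F$ be a smooth fibre. Sections over a disk about $0$ define classes $s_j\in HF(\phi)$, and sections over the complementary disk define classes $s'_k\in HF(\phi^{-1})$. The products $s_js_k'$ count closed sections. Two applications of Theorem \ref{thm:local} show that these products generate the unit ideal of $HF(\id)$. In mirror symmetry, $\phi$ is expected to correspond to a line bundle and $\bigoplus_l HF(\phi^l)$ to contain its section ring, see \cite{JYZ,BH}. Our argument imitates the proof that a line bundle is trivial if both it and its dual are base point free.

\emph{Classes annihilated by a section count}: Away from the vanishing locus of $F$, a degeneration is symplectically a product, and its only sections of area zero are constant. So the cone of multiplication by $s_j$ does not see Hamiltonians supported in this region. For a single node, this is visible in Seidel's exact triangle \cite{Sei03}. We deduce that if $s_j^ma=0$, then the spectral invariant of $a$ stays bounded below under all such Hamiltonians. The deduction adapts a continuity argument of Ostrover \cite{Ost}.

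\emph{Moving the vanishing locus}: Changing the K\"ahler class by a small multiple of the $j$th component of the central fibre moves the vanishing locus without changing $F$. This is where the $N$ classes $s_j$ come from. We arrange that the $N$ product regions support a Poisson commuting partition of unity. Multiplying the $N$ bounds then gives $a^N=0$, in the manner of the non-displaceable fibre theorem of Entov and Polterovich \cite{EP}.

\subsection{Structure of the exposition}

Part 1 contains the Floer theory. Section \ref{sec:floer} sets up the maps induced by fibrations. As in \cite{Pie}, the virtual techniques behind these maps are imported. Section \ref{subsec:counts} states what we use and explains why it applies to our fibrations. Section \ref{sec:caps} proves the bound on spectral invariants. Section \ref{sec:proofs} proves the main results, assuming one geometric lemma.

Part 2 proves that lemma and uses no holomorphic curves. Section \ref{sec:circle} constructs Hamiltonian circle actions near a semistable fibre, and Section \ref{sec:geometry} uses them to move the vanishing locus.

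\part{Floer theory}

\section{Floer cohomology and fibrations}\label{sec:floer}

\subsection{Definitions}

\begin{notn}
Let $(F,\omega_F)$ be a closed connected symplectic manifold. For a symplectomorphism $\psi$, let $Y_\psi\to\IR/\IZ$ be its mapping torus, with base coordinate $t$ and the closed $2$-form induced by $\omega_F$. Let $\Lambda$ be the field of series $\sum c_iT^{r_i}$ with $c_i\in\IC$ and real exponents $r_i\to\infty$. The \emph{valuation} $\val$ of a non-zero vector in $\Lambda^n$ is the least exponent that occurs in it, and $\val(0)=\infty$.
\end{notn}

\begin{lem}\label{lem:max}
The valuation attains a finite maximum on every non-empty affine subspace of $\Lambda^n$ that does not contain $0$.
\end{lem}

\begin{proof}
Let $V$ be the direction of the subspace. Gaussian elimination with pivots of least valuation gives a basis of $V$ whose vectors have valuation zero, entry $1$ in their own pivot position, and entry $0$ in the other pivot positions. The subspace contains a vector $y$ that vanishes in all pivot positions. For $v\in V$, we have $\val(y+v)=\min(\val y,\val v)\leq\val y$.
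\end{proof}

\begin{defn}\label{defn:fibration}
Let $\Sigma$ be a Riemann sphere with one output puncture and finitely many input punctures, each with cylindrical coordinates. A \emph{fibration} over $\Sigma$ is an almost complex manifold $(E,J)$ with a closed $2$-form $\Omega$ and a proper holomorphic map $p:E\to\Sigma$ such that
\begin{enumerate}
\item $p$ has finitely many critical values, and $\Omega$ tames $J$ on $\ker dp$, and
\item near each puncture, $(E,\Omega)$ is identified with the product of a half-line and some $Y_\psi$. There $J$ is translation invariant, is compatible with $\omega_F$ on the fibres, and preserves the horizontal distribution.
\end{enumerate}
The \emph{horizontal distribution} is the $\Omega$-orthogonal complement of $\ker dp$ at the regular points of $p$. The \emph{curvature} is the restriction of $\Omega$ to it. We call $\psi$ the \emph{monodromy} at the puncture.
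\end{defn}

\begin{defn}
A fibration is \emph{non-negative} if, at every point, either $\Omega$ tames $J$, or the curvature is zero and $J$ preserves the horizontal distribution. It has \emph{defect at most $c$} if it becomes non-negative after adding to $\Omega$ the pull-back of a compactly supported $2$-form on $\Sigma$ of integral $c$.
\end{defn}

If the curvature is non-negative, we can make the fibration non-negative by changing $J$. Indeed, $\Omega$ tames $J$ near the critical points, and we cut off the horizontal-to-vertical component of $J$ inside that neighborhood. We always choose $J$ in this way.

If the defect is at most $c$, every holomorphic section $u$ has area $\int u^*\Omega\geq -c$. In a non-negative fibration, a holomorphic section of area zero is horizontal. Note that a section never meets a critical point of $p$.

\subsection{Counting sections}\label{subsec:counts}

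A \emph{stable section} is a holomorphic section together with sphere bubbles in fibres and non-constant Floer trajectories at the punctures. The next two theorems are the standard formalism of relative invariants \cite{PSS,Sei97,Sei03}, with virtual counts. We discuss their foundations after stating both.

\begin{thm}\label{thm:package}
If $\psi$ has non-degenerate fixed points, they form a basis of a $\IZ/2$-graded complex $(CF(\psi),d)$ over $\Lambda$. A fibration with non-degenerate monodromies $\psi_1,\dots,\psi_k$ at the inputs and $\psi_0$ at the output induces an even chain map
\[ \Phi_E:CF(\psi_1)\otimes\cdots\otimes CF(\psi_k)\to CF(\psi_0). \]
\begin{enumerate}
\item Each matrix entry of $\Phi_E$ is a sum $\sum_A n_AT^{\Omega(A)}$ over relative homology classes. Here $n_A=0$ if $A$ contains no stable section, and $n_A=\pm1$ if it contains exactly one, which is smooth, regular, and of index zero. The entries of $d$ similarly count non-constant stable trajectories. So $d$ strictly raises valuations.
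\item Fibrations that are joined by a path of fibrations with the same ends, along which $\Omega$ changes by differentials of compactly supported forms, induce chain homotopic maps. Up to chain homotopy, gluing of fibrations induces composition and product cylinders induce the identity.
\item These homotopies are counts of the same kind. So they lower valuations by at most $c$ if the fibrations along the path have defect at most $c$, or if the defects of the glued pieces add up to at most $c$.
\end{enumerate}
\end{thm}

Write $HF(\psi)$ for the cohomology. For $a\in HF(\psi)$, let $\val(a)$ be the supremum of the valuations of its representatives. By Lemma \ref{lem:max}, it is finite for $a\neq0$.

\begin{con}\label{con:continuation}
Let $H$ be a function on $Y_\psi$. Adding $d(H\,dt)$ to the $2$-form gives another mapping torus. After reparametrizing $t$, we regard $H$ as a time-dependent Hamiltonian on $F$ that is supported in $0<t<1$, and we write the new monodromy as $\phi_H\psi$. A function $f$ on $F$ stands for $\kappa(t)f$, where $\kappa$ is a bump function of integral one.

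Let $H_s$ move monotonically along the segment from $H$ to $H'$. The \emph{continuation cylinder} is $\IR\times Y_\psi$ with the form $\omega_F+d(H_s\,dt)$. Its defect is at most $\|H-H'\|\coloneqq\sup|H-H'|$. By Theorem \ref{thm:package}, it induces an isomorphism on cohomology that changes $\val$ by at most $\|H-H'\|$. So $HF(\psi)$, its valuation, and the maps $\Phi_E$ on cohomology extend to degenerate monodromies, by perturbing and letting $\|H\|\to0$.
\end{con}

\begin{thm}\label{thm:pss}
There is an isomorphism $HF(\id)\cong H^*(F;\Lambda)$ with the following property. Let $E$ be a fibration over the cylinder with both monodromies equal to the identity. Let $\overline E\to\IP^1$ be the closed symplectic manifold obtained by filling in two fibres, and let $i$ denote the inclusion of either one. Then
\[ \Phi_E=\sum_\beta T^{\Omega(\beta)}\,i^*G_\beta i_*, \]
where $\beta$ runs over section classes and $G_\beta$ is the two-point genus zero Gromov--Witten class of $\overline E$.
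\end{thm}

For arbitrary closed $F$, the virtual constructions behind these theorems are carried out for Hamiltonian Floer theory in \cite{FO}, \cite[\S10]{Par} and \cite{FOOO21}. Products, the isomorphism in Theorem \ref{thm:pss}, and the gluing to closed Hamiltonian fibrations are treated in \cite{FOOO19}. These references do not include singular fibres or non-Hamiltonian monodromy. However, the passage from moduli spaces to counts and their relations is formal \cite{FOOO20,Par}. Its geometric inputs are compactness, local charts, and orientations, and the two extra features do not affect them.

\emph{Compactness}: Over a compact part of $\Sigma$, the form $\Omega+p^*\varpi$ tames $J$ for a large area form $\varpi$. A bound on $\int u^*\Omega$ bounds the area of a section for this form. So Gromov compactness applies in the smooth manifold $E$. The limit is a section with bubbles, and the bubbles lie in fibres since $p\circ u=\id$. Over the ends, the equation is Floer's equation, and Floer's compactness theorem applies. So the stable sections of bounded area form a compact space. Apart from the endpoints of a parameter, its codimension one strata come only from breaking at a fixed point.

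\emph{Local charts}: A holomorphic curve of degree one over $\Sigma$ is automatically a section with bubbles. So we may regard stable sections as curves in the smooth almost complex manifold $E$. Stabilizing bubbles, adding obstruction spaces, and gluing at nodes then make no reference to $p$, and are done as in Gromov--Witten theory \cite[Appendix B]{Par}. Choose the obstruction spaces to be vertical over the ends, so that solutions of the thickened equation remain sections there. Gluing at a fixed point takes place near the corresponding closed orbit in $Y_\psi$. A germ of a symplectomorphism at a fixed point is Hamiltonian. So this neighborhood is isomorphic to a neighborhood of a non-degenerate Hamiltonian orbit, and the gluing analysis is that of \cite[Appendix C]{Par}.

\emph{Orientations}: All asymptotic orbits are simply covered, and the operators on bubbles are homotopic to complex linear ones. So the usual orientation lines of fixed points orient the moduli spaces coherently, and isotropy comes only from bubbles.

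Finally, for projective varieties the symplectic and algebraic Gromov--Witten classes agree \cite{LT,Sie}. So the two meanings of $G_\beta$ are consistent.

\subsection{The Floer algebra}

The flat fibration over the pair of pants defines a product $HF(\psi)\otimes HF(\psi')\to HF(\psi\psi')$. The trivial fibration over $\IC$ defines $1\in HF(\id)$. Let $u_H\in HF(\phi_H)$ be the image of $1$ under continuation.

\begin{lem}\label{lem:algebra}
The sum $\bigoplus_\psi HF(\psi)$ is an associative unital algebra. For $a\in HF(\psi)$ and $b\in HF(\psi')$:
\begin{enumerate}
\item $\val(ab)\geq\val(a)+\val(b)$.
\item The even part of $HF(\id)$ is central, and $a\,u_H=u_{H\circ\psi^{-1}}\,a$.
\item Left multiplication by $u_H$ is the continuation isomorphism.
\item $u_fu_g=u_{f+g}$ for Poisson commuting functions $f$ and $g$, and $u_M=T^M$ for a constant $M$.
\end{enumerate}
\end{lem}

\begin{proof}
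A flat fibration has defect zero, which gives (i). In the associativity and unit relations, in (iii), and in the first part of (iv), the two sides are induced by homotopic glued fibrations. A constant $M$ adds $M$ to every area and changes nothing else.

The half twist that exchanges the two inputs gives a homotopy of flat fibrations. It shows that $ab=(-1)^{|a||b|}(\psi_*b)\,a$, where $\psi_*:HF(\psi')\to HF(\psi\psi'\psi^{-1})$ is conjugation (compare \cite{Kru}). Taking $\psi=\id$, or $b=u_H$, gives (ii).
\end{proof}

We will often use the following consequence of (ii) and (iii). For homogeneous $s$ and $a$,
\begin{equation}\label{eq:powers}
(u_Hs)^ma=0\quad\Longleftrightarrow\quad s^ma=0.
\end{equation}

\section{Classes annihilated by caps}\label{sec:caps}

\subsection{Main result}

\begin{defn}
A \emph{cap} is a fibration over $\IC$ with no inputs. If its monodromy is $\phi$, it defines a class in $HF(\phi)$. A cap is \emph{trivial over} an open set $W\subset F$ if it is non-negative, $\phi|_W=\id$, and there is an open embedding $\IC\times W\to E$ over $\IC$ that pulls $\Omega$ back to $\omega_F$ and is the obvious inclusion over the end.
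\end{defn}

If two caps are trivial over $W$, then so is the cap obtained by gluing them into the flat pair of pants. So the classes of such caps are closed under products.

\begin{prop}\label{prop:support}
Let $s\in HF(\phi)$ be the class of a cap that is trivial over $W$. If $a\in HF(\psi)$ satisfies $sa=0$, then there is a constant $C$ such that
\[ \val(u_f\,a)\geq-C \]
for every smooth function $f$ with compact support in $W$.
\end{prop}

We may assume that $a\neq0$. We will bound $\val(u_fa)$ from below by an invariant of the cone of $s$, and then show that this invariant does not depend on $f$.

\subsection{An invariant of the cone}

\begin{con}
Glue the cap into the first input of the flat pair of pants with input monodromies $\phi$ and $\psi$. This gives a non-negative fibration $(E,\Omega)$ over the cylinder. Choose a strip that joins the input to the output and avoids the cap. Adding $d(H\,dt)$ to $\Omega$ over the strip creates no curvature. We position the strip so that the resulting non-negative fibration $E_H$ has monodromies $\phi_H\psi$ and $\phi\phi_H\psi$. Call $H$ \emph{generic} if both are non-degenerate. In that case, let
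\[ \sigma_H:CF(\phi_H\psi)\to CF(\phi\phi_H\psi) \]
be the induced chain map. It does not lower valuations, and on cohomology it is multiplication by $s$. By Lemma \ref{lem:algebra}, $s\,u_Ha=u_{H\circ\phi^{-1}}\,sa=0$.

A \emph{lift} is a pair of cochains $(y,y')$ with
\[ dy=0,\qquad [y]=u_Ha,\qquad dy'=\sigma_Hy. \]
The lifts form a non-empty affine space that does not contain $0$. By Lemma \ref{lem:max}, we may define
\[ \mu(H)\coloneqq\max_{\text{lifts}}\ \min(\val y,\val y'). \]
Clearly $\mu(H)\leq\val(u_Ha)$.
\end{con}

\begin{lem}\label{lem:lipschitz}
For generic $H$ and $H'$, we have $|\mu(H)-\mu(H')|\leq\|H-H'\|$.
\end{lem}

\begin{proof}
Let $c$ and $c'$ be the continuation maps from $H$ to $H'$ at the input and at the output. By gluing, both $\sigma_{H'}c$ and $c'\sigma_H$ come from $E$ with the form $\Omega+d(H_s\,dt)$ over the strip. In the first case $H_s$ moves from $H$ to $H'$ near the input, and in the second case near the output. Sliding this transition along the strip gives a path of fibrations of defect at most $\|H-H'\|$. So
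\[ \sigma_{H'}c-c'\sigma_H=dh+hd, \]
where $c$, $c'$ and $h$ lower valuations by at most $\|H-H'\|$. If $(y,y')$ is a lift for $H$, then $(cy,c'y'+hy)$ is a lift for $H'$. This gives one inequality, and the other follows by symmetry.
\end{proof}

Taking $H=H'$ shows that $\mu(H)$ does not depend on auxiliary choices.

\begin{notn}
Fix $f$ with compact support in $W$, and a Hamiltonian $P$. For $0\leq\lambda\leq1$, let $H_\lambda$ be $P$ followed by $\lambda f$, on disjoint time intervals. So $\phi_{H_\lambda}=\phi_{\lambda f}\phi_P$. We assume that $H_0$ is generic. A \emph{generator} for $\lambda$ is a fixed point of $\phi_{H_\lambda}\psi$ or of $\phi\phi_{H_\lambda}\psi$.
\end{notn}

Since $\phi$ is the identity on $W$, these two maps have the same fixed points in $W$.

\begin{lem}\label{lem:leading}
If $H_\lambda$ is generic and $x\in W$ is a generator, then $\sigma_{H_\lambda}(x)=\pm x$ modulo terms of positive valuation.
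\end{lem}

\begin{proof}
A stable section of area zero has no bubbles and no broken trajectories, and it is horizontal. So it is determined by its input. Since $\phi$ fixes $x$, the horizontal section with input $x$ is single-valued over the pair of pants. It extends over the cap as the constant section of $\IC\times W$. Its output is $x$.

Near this section the fibration is flat, and is isomorphic to a neighborhood of the constant trajectory at $x$. So the section is holomorphic of index zero. By the energy identity for the linearized flat connection, an element of the kernel of the linearized operator is parallel. It decays at the ends, so it vanishes. Hence the section is regular, and Theorem \ref{thm:package}(i) applies.
\end{proof}

\begin{lem}\label{lem:spectral}
There is a countable subgroup $\Gamma\subset\IR$ that contains $\mu(H_\lambda)$ whenever $H_\lambda$ is generic.
\end{lem}

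\begin{proof}
We first grade the complexes. The $2$-form of $E_{H_\lambda}$ is $\Omega_0+\lambda\,d\gamma$, where $\gamma=\kappa(t)f\,dt$ is supported over the strip. Fix a reference cycle in each class of $H_1(E;\IZ)$. A generator $x$ determines a horizontal loop $\ell_x$ in an end of $E$. Choose a $2$-chain $w$ whose boundary is $\ell_x$ minus its reference cycle, and set
\[ \sA_\lambda(x)\coloneqq\int_w\Omega_0+\lambda\int_{\ell_x}\gamma. \]
This is well-defined modulo the periods of $\Omega_0$. Fix a cocycle $y_0$ representing $u_{H_0}a$. Let $\Gamma$ be generated by the periods of $\Omega_0$, the exponents in $y_0$, and the numbers $\sA_0(x)$ of the generators for $\lambda=0$.

Give the monomial $T^rx$ the \emph{weight} $r-\sA_\lambda(x)\in\IR/\Gamma$. By Stokes' theorem, the area of a stable section is congruent modulo $\Gamma$ to the value of $\sA$ at the output minus its value at the input. So the differentials, $\sigma_{H_\lambda}$, and the continuation map from $H_0$ to $H_\lambda$ all preserve weights. The cocycle $y_0$ has weight zero. So $u_{H_\lambda}a$ has a representative of weight zero, and the weight zero part of a lift is again a lift. Taking this part does not lower valuations. Therefore $r\coloneqq\mu(H_\lambda)$ is attained by a lift $(y,y')$ of weight zero.

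If a generator $x$ lies outside $\supp f$, then $\ell_x$ avoids the support of $\gamma$. Here we use that $\phi_{\lambda f}$ and $\phi$ preserve $\supp f$. So $x$ is also a generator for $\lambda=0$, and $\sA_\lambda(x)\in\Gamma$.

Suppose that $r\notin\Gamma$. Let $\bar y$ and $\bar y'$ be the coefficients of $T^r$ in $y$ and $y'$. They only involve generators with $\sA_\lambda(x)\equiv r$ modulo $\Gamma$, and these lie in $\supp f\subset W$. Now $\sigma_{H_\lambda}y=dy'$ has valuation greater than $r$. So $\bar y=0$, by Lemma \ref{lem:leading}. The same lemma gives a complex linear combination $z$ of generators with $\sigma_{H_\lambda}z=\bar y'$ modulo terms of positive valuation. Then
\[ (y-T^rdz,\ y'-T^r\sigma_{H_\lambda}z) \]
is a lift whose two entries have valuation greater than $r$. This contradicts the definition of $r$.
\end{proof}

We prove Proposition \ref{prop:support}.

\begin{proof}
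Fix one generic Hamiltonian $Q$, independently of $f$. Choose a finite-dimensional space of Hamiltonians whose vector fields span every tangent space of $F$. By Sard's theorem and Fubini's theorem, almost every small $P$ in this space makes $H_\lambda$ generic for $\lambda=0$ and for almost every $\lambda$.

For such $P$, the function $\lambda\mapsto\mu(H_\lambda)$ extends to a Lipschitz function on $[0,1]$, by Lemma \ref{lem:lipschitz}. It sends the non-generic parameters to a null set, and the others to a countable set, by Lemma \ref{lem:spectral}. Its image is an interval of measure zero, so it is constant. Hence, for almost every $\lambda$,
\[ \val(u_{H_\lambda}a)\geq\mu(H_\lambda)=\mu(H_0)\geq\mu(Q)-\|Q-H_0\|. \]
Letting $\lambda\to1$ and $P\to0$ gives $\val(u_fa)\geq\mu(Q)-\|Q\|$.
\end{proof}

\section{Proof of main theorems}\label{sec:proofs}

\begin{notn}\label{notn:setup}
Let $\pi:X\to\ID$ be as in Theorem \ref{thm:local}, and let $J$ be the complex structure of $X$. Write $D=\pi^{-1}(0)=D_1\cup\dots\cup D_N$. Let $\ID_\delta$ be the closed disk of radius $\delta$. A \emph{taming form} is a closed $2$-form on $X$ that tames $J$.
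\end{notn}

\begin{con}\label{con:cap}
Let $\omega$ be a taming form, and let $\Delta$ be a closed disk in the base with no critical values except possibly its centre. Choose a radial map $\IC\to\Delta$ that is the identity near the centre, is non-decreasing in the radius, and sends all large circles to $\partial\Delta$. The pull-back of $(X,\omega)$ has non-negative curvature and is flat near infinity. So it is a non-negative cap. Denote its class by $s(\Delta,\omega)$.
\end{con}

All of the geometry that we need is in the following lemma, which is proved in Part 2.

\begin{lem}\label{lem:geometry}
Any taming form can be changed, by an exact form supported in a prescribed neighborhood of $D$, to a taming form $\omega$ with the following property. For all small $\delta>0$, let $F=\pi^{-1}(\delta)$ and let $\phi$ be the monodromy of $\omega$ along $\partial\ID_\delta$. There are taming forms $\omega_1,\dots,\omega_N$ that agree with $\omega$ outside $\pi^{-1}(\ID_{\delta/2})$, and smooth functions $f_1,\dots,f_N$ on $F$, such that
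\begin{enumerate}
\item $\sum_jf_j=1$, $\{f_j,f_k\}=0$, and $f_j\circ\phi=f_j$, and
\item for each $j$, some class of the form $u_H\,s(\ID_\delta,\omega_j)$ is the class of a cap that is trivial over a neighborhood of $\supp f_j$.
\end{enumerate}
\end{lem}

\subsection{The local theorem}

We prove Theorem \ref{thm:local}, with $s_j\coloneqq s(\ID_\delta,\omega_j)$.

\begin{proof}
Suppose that $s_j^ma=0$ for all $j$. By \eqref{eq:powers} and Lemma \ref{lem:geometry}(ii), $a$ is annihilated by the class of a cap that is trivial near $\supp f_j$. Proposition \ref{prop:support} gives a constant $C$ such that
\[ \val(u_{-Mf_j}\,a)\geq-C \]
for all $j$ and all $M>0$. The $f_j$ are invariant under $\phi^l$, so each $u_{-Mf_j}$ commutes with $a$. They also Poisson commute and sum to one. So Lemma \ref{lem:algebra} gives
\[ \prod_{j=1}^N(u_{-Mf_j}\,a)=u_{-M}\,a^N=T^{-M}a^N. \]
Therefore $\val(a^N)\geq M-NC$ for every $M$, and $a^N=0$.
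\end{proof}

\subsection{Inverting the count of sections}

We prove Theorem \ref{thm:sections}.

\begin{proof}
Start with a K\"ahler form on $X$, and apply Lemma \ref{lem:geometry} in disjoint neighborhoods of $X_0$ and $X_\infty$. This gives one taming form $\omega$, together with modifications $\omega_j$ near $X_0$ and $\omega'_k$ near $X_\infty$. Let $F$, $\phi$ and $s_j$ be the data at $0$, and let $N$ be the number of components of $X_0$. Set
\[ s_k'\coloneqq s(\{|z|\geq\delta\},\omega_k')\in HF(\phi^{-1}). \]
Parallel transport along rays identifies $F$ with a fibre near $\infty$, and identifies the annulus between them with a continuation cylinder, up to homotopy. So $s_k'=u_Hs_k''$, where the $s_k''$ are the classes of Theorem \ref{thm:local} at $\infty$.

Let $A$ be the even part of $HF(\id)$. It is a finite-dimensional commutative algebra, and it is central in the Floer algebra. We claim that the elements $s_js'_k\in A$ generate the unit ideal. If not, they lie in a common maximal ideal. Let $e\neq0$ be the idempotent of the corresponding local factor of $A$. Then $(s_js_k')^me=0$ for some $m$ and all $j,k$. Since $s_js_k'$ is central, $(s_js'_k)^m=s_j^m(s_k')^m$. So
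\[ s_j^m\cdot\big((s_k')^me\big)=0\qquad\text{for all }j,k. \]
Apply Theorem \ref{thm:local} at $0$ to $(s_k')^me\in HF(\phi^{-m})$. It gives $(s_k')^{mN}e=0$ for all $k$. By \eqref{eq:powers}, also $(s_k'')^{mN}e=0$ for all $k$. Now Theorem \ref{thm:local} at $\infty$ shows that $e$ is nilpotent, a contradiction. This proves the claim. Since $A$ has finitely many maximal ideals, some rational linear combination of the $s_js'_k$ is invertible.

Next, we identify multiplication by $s_js_k'$ on $HF(\id)$. It is induced by a flat fibration over a sphere with four punctures, two of which are filled by the caps. The other two have trivial monodromy. Filling them leaves the two caps joined by a flat annulus. This closed manifold is the pull-back of $X$, with the form $\omega_{jk}\coloneqq\omega_j+\omega_k'-\omega$, along a map $\IP^1\to\IP^1$ that collapses an annulus onto $\partial\ID_\delta$. Deform this map to a diffeomorphism, keeping it fixed near $0$ and $\infty$, and add a large area form from the base. We see that the closed manifold is symplectically deformation equivalent to $X$ with its K\"ahler form. By Theorem \ref{thm:pss}, multiplication by $s_js'_k$ is
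\[ \sum_\beta T^{\omega_{jk}(\beta)}\,i_\delta^*G_\beta i_{\delta*}. \]

Let $L\subset\operatorname{End}H^*(F)$ be the $\IQ$-span of the operators $i_\delta^*G_\beta i_{\delta*}$. We have shown that $L\otimes\Lambda$ contains an invertible operator. So the determinant is a non-zero polynomial on $L$, and $L$ contains an invertible operator $i_\delta^*Gi_{\delta*}$. Finally, if $P$ is parallel transport along a path from $s$ to $t$ in $\IC^\times$, then
\begin{equation}\label{eq:transport}
i_{s*}=i_{t*}P\qquad\text{and}\qquad i_t^*=Pi_s^*.
\end{equation}
So $i_t^*Gi_{s*}$ is invertible for all $s$ and $t$.
\end{proof}

\subsection{Producing the cycles}

We prove Theorem \ref{thm:main}.

\begin{proof}
First let $B=\IC^\times$. Paths lift along $z\mapsto z^k$, so we may pull the family back along this map. For sufficiently divisible $k$, the pull-back is a disjoint union of families with connected fibres. By semistable reduction \cite{KKMS}, we may also assume that each of these has a compactification as in Theorem \ref{thm:sections}. It suffices to treat one of them.

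Let $P$ be parallel transport from $s$ to $t$. The maps $S_{st}\coloneqq i_t^*Gi_{s*}$ and $S_{tt}$ are algebraic, and \eqref{eq:transport} gives $S_{st}=S_{tt}P$. By the Cayley--Hamilton theorem, $S_{tt}^{-1}$ is a rational polynomial in $S_{tt}$. So $P=S_{tt}^{-1}S_{st}$ is algebraic. As $P$ preserves degrees, it is induced by the component of dimension $\dim X_t$ of the resulting cycle.

Now let $B$ be any $\IC^\times$-connected variety, with universal cover $\widetilde B$. Let $Z\subset\widetilde B\times\widetilde B$ be the set of pairs between which parallel transport is algebraic. The relative Hilbert scheme of $\sX\times\sX\to B\times B$ has countably many components, and each is proper over the base. So $Z$ is a countable union of closed analytic subsets. By the first case, the image of $Z$ contains a dense open subset of $B\times B$. So one of these analytic subsets has positive measure, and it is all of $\widetilde B\times\widetilde B$.
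\end{proof}

We prove Corollary \ref{cor:main}.

\begin{proof}
Algebraic maps preserve algebraic classes, which gives (i). A path and its reverse give mutually inverse morphisms of homological motives. Homologically trivial endomorphisms of a Kimura finite motive are nilpotent \cite{Kim}. So in that case the isomorphism lifts to Chow motives, which gives (ii). An isomorphism of homological motives identifies Hodge classes and identifies algebraic classes. The Lefschetz standard conjecture for an $n$-fold is equivalent to the existence of algebraic isomorphisms $H^{2n-i}\to H^i$ for all $i\leq n$ \cite{Kle}. This gives (iii).
\end{proof}

\begin{rem}\label{rem:uniruled}
In Theorem \ref{thm:sections}, some $G_\beta$ is non-zero on the class of a point. So every point of $X$ lies on a genus zero stable map of section class. Hence $X$ is uniruled and has a section. Now let $M\to\IP^1$ be any surjective morphism of smooth projective varieties that is smooth over $\IC^\times$. By semistable reduction, $M$ is dominated generically finitely by such an $X$, over a map $z\mapsto z^k$. So $M$ is uniruled and has a genus zero multisection. This is \cite[Theorem 1.2]{Pie} without the hypothesis on $c_1$.
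\end{rem}

\part{Symplectic deformations near a semistable fibre}

We keep Notation \ref{notn:setup}. Compatible circle actions near a normal crossings fibre go back to Clemens \cite{Cle}, and symplectic versions appear in \cite{McL,TMZ}. We need a version in which $\pi$ and $J$ stay fixed, so we give a proof.

\section{Circle actions}\label{sec:circle}

\subsection{Rotation systems}

\begin{defn}
A \emph{rotation system} for $D_1,\dots,D_i$ consists of the following data for each $k\leq i$. There is a smooth function $r_k\geq0$ near $D_k$ that vanishes exactly on $D_k$, with non-degenerate normal Hessian. There is also an action $R_k$ of $\IR/\IZ$ near $D_k$ that fixes $D_k$ pointwise. We require that
\begin{enumerate}
\item $\pi\circ R_k^\theta=e^{2\pi\sqrt{-1}\,\theta}\pi$, and
\item near $D_k\cap D_l$, the action $R_k$ commutes with $R_l$ and preserves $r_l$, for all $k,l\leq i$.
\end{enumerate}
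A tensor is \emph{symmetric} if, for each $k$, it is $R_k$-invariant near $D_k$.
\end{defn}

By (i) and the connectedness of the circle, $R_k$ preserves every component $D_l$ of $D$. It acts complex linearly on the normal bundle $\sN_l$ of $D_l$. Indeed, since $D$ is reduced, $d\pi$ is a complex linear trivialization of $\sN_l$ over a dense subset of $D_l$.

\begin{con}\label{con:average}
For small $\eta>0$, the sets $U_k=\{r_k<\eta\}$ and $U_k\cap U_l$ are $R_k$-invariant, and (ii) holds on $U_k\cap U_l$. Let $Y_k$ be the generator of $R_k$, and let $A_k$ denote averaging over $R_k$. Let $\chi_k$ be a cut-off function of $r_k$ that has compact support in $U_k$ and equals one on $U'_k=\{r_k<\eta/2\}$. The operation
\[ \Xi\mapsto(1-\chi_k)\,\Xi+\chi_kA_k\Xi \]
makes a tensor $R_k$-invariant on $U_k'$. It preserves $R_l$-invariance on $U'_l$. So applying it for each $k$ in turn \emph{symmetrizes} the tensor. This also makes sense for germs of tensors along any component of $D$.

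For a closed $2$-form $\tau$, Cartan's formula gives
\[ A_k\tau-\tau=d(h_k\tau),\qquad h_k\tau\coloneqq\int_0^1(1-\theta)\,(R_k^\theta)^*\iota_{Y_k}\tau\ d\theta. \]
We symmetrize closed forms by using the operations $\tau\mapsto\tau+d(\chi_kh_k\tau)$ instead. The result is closed and, for each $k$, is $R_k$-invariant on $U_k'$.
\end{con}

\begin{lem}\label{lem:rotation}
There is a rotation system for $D_1,\dots,D_N$ in which each $R_k$ is scalar rotation in a tubular neighborhood of $D_k$, modelled on $\sN_k$, where $\pi$ is fibrewise complex linear.
\end{lem}

\begin{proof}
Suppose that we have a system for $D_1,\dots,D_{i-1}$. A vector field $V$ near $D_i$ is \emph{Euler-like} if $Vg-g$ vanishes to second order on $D_i$ whenever $g$ vanishes on $D_i$. By \cite{BLM}, such a field is the image of the Euler field of $\sN_i$ under a unique germ of tubular neighborhood embedding.

We want an Euler-like field with $V\pi=\pi$. Locally, $\pi$ is a product of holomorphic coordinates, and we can take the generator of real scaling in the coordinate that defines $D_i$. Both conditions are preserved by convex combinations with variable coefficients, and by the actions $R_k$ for $k<i$. So we can patch the local fields and symmetrize the result.

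In the tubular neighborhood determined by $V$, the function $\pi$ is smooth and fibrewise homogeneous of degree one. So it equals its normal derivative along $D_i$, which is complex linear. Let $R_i$ be scalar rotation. Then (i) holds. By uniqueness, the tubular neighborhood embedding is $R_k$-equivariant near $D_k\cap D_i$. Since $R_k$ is complex linear on $\sN_i$, it commutes with $R_i$ there.

To get $r_i$, take any function with the required vanishing, symmetrize it for $R_1,\dots,R_{i-1}$, and average it over $R_i$. Finally, for $k<i$, replace $r_k$ by $(1-\chi_i)r_k+\chi_iA_ir_k$, where $\chi_i$ is a cut-off function of $r_i$ with small support. This makes $r_k$ invariant under $R_i$ near $D_i$ and keeps its other properties.
\end{proof}

Fix such a system from now on.

\subsection{Symmetric taming forms}

\begin{lem}\label{lem:taming}
Any taming form can be changed to a symmetric taming form by the differential of a $1$-form supported in a prescribed neighborhood of $D$.
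\end{lem}

\begin{proof}
Suppose that $\omega$ is $R_k$-invariant near $D_k$ for each $k<i$. Choose a $1$-form $\gamma$ near $D_i$ that vanishes at the points of $D_i$, such that $d\gamma$ at these points is the pull-back of a positive area form on $\sN_i$. These conditions are convex and are preserved by all of the actions. So we may take $\gamma$ to be symmetric.

Along $D_i$, the quadratic form $d\gamma(v,Jv)$ is non-negative with kernel $TD_i$. On $TD_i$, the form $A_i\omega$ agrees with $\omega$. By compactness, for a large constant $C$ the form
\[ \omega'\coloneqq A_i\omega+C\,d\gamma=\omega+d\xi,\qquad\xi\coloneqq h_i\omega+C\gamma, \]
tames $J$ near $D_i$. It is $R_i$-invariant.

Both $\xi$ and $dr_i$ vanish at the points of $D_i$. So $|dr_i\wedge\xi|\leq C'r_i$ for some constant $C'$. For any $\varepsilon>0$, there is a function $0\leq\chi(r)\leq1$ that equals one near zero, has arbitrarily small support, and satisfies $|r\chi'(r)|\leq\varepsilon$. Then
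\[ \omega+d(\chi(r_i)\,\xi)=(1-\chi)\,\omega+\chi\,\omega'+\chi'(r_i)\,dr_i\wedge\xi \]
tames $J$ for small $\varepsilon$. It equals $\omega'$ near $D_i$. For $k<i$, it is still $R_k$-invariant near $D_k$, because $r_i$ and $\xi$ are. The lemma follows by induction on $i$.
\end{proof}

\section{Proof of Lemma \ref{lem:geometry}}\label{sec:geometry}

Let $\omega$ be given by Lemma \ref{lem:taming}. Choose $\eta$ in Construction \ref{con:average} so that $\omega$ is $R_k$-invariant on $U_k$ for each $k$.

\subsection{Moment maps}

Fix an open disk bundle $V_k\subset U_k'$ in the tubular neighborhood of $D_k$. Let $\tau$ be a closed $2$-form that is $R_k$-invariant on $U_k'$ for each $k$. For $x\in V_k$, let $\rho^\tau_k(x)$ be the integral of $\tau$ over the disk $\{\zeta x:|\zeta|\leq1\}$. By Stokes' theorem,
\[ d\rho_k^\tau=-\iota_{Y_k}\tau. \]

\begin{lem}\label{lem:moment}
Suppose that $\tau$ is also a taming form.
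\begin{enumerate}
\item The function $\rho_k^\tau$ vanishes to second order on $D_k$, with positive definite normal Hessian.
\item The differences $\rho^\tau_k-\rho^\tau_l$ are locally constant along $\tau$-horizontal paths.
\item The restrictions of these differences to a smooth fibre Poisson commute.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v\neq0$ be tangent to a fibre of $V_k$ at a point of $D_k$. By invariance, $v$ is $\tau$-orthogonal to $TD_k$. The vector $Jv$ differs from the quarter rotation of $v$ by an element of $TD_k$, and $\tau(v,Jv)>0$. So $\tau$ is positive on the fibres of $V_k$ near $D_k$. This gives (i).

The field $Y_k-Y_l$ is tangent to the fibres of $\pi$. So it is $\tau$-orthogonal to horizontal vectors, which gives (ii). For the same reason, it is the Hamiltonian field of the restriction of $\rho_k^\tau-\rho_l^\tau$ to a fibre. Since $R_k$ preserves $\tau$ and $Y_i$, the function $Y_k\rho_i^\tau$ is locally constant. Its average over an $R_k$-orbit is zero, so it vanishes. This gives (iii).
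\end{proof}

\begin{con}\label{con:forms}
Write $\rho_k=\rho_k^\omega$. After shrinking $V_k$, it is positive off $D_k$. Choose $\varepsilon>0$ so small that each set $\{\rho_k\leq5\varepsilon\}$ is compact in $V_k$ and that the $R_k$-orbits through $\{\rho_k\leq5\varepsilon\}\cap\{\rho_l\leq5\varepsilon\}$ stay in $V_l$. Outside $\{\rho_k\leq5\varepsilon\}$, we declare all moment maps with index $k$ to be $+\infty$. Let $\delta$ be so small that $\min_k\rho_k<\varepsilon$ on $\pi^{-1}(\ID_\delta)$, and that $\ID_\delta$ contains no non-zero critical value.

Take a closed $2$-form with support in $\{|\pi|<\delta/2\}$ that represents the Poincar\'e dual of $D_j$ in compactly supported cohomology. Let $\tau_j$ be its symmetrization. The actions preserve $|\pi|$, so $\tau_j$ has the same two properties. For $0<b<\varepsilon$, set
\[ \omega_j\coloneqq\omega-b\,\tau_j,\qquad\rho_{jk}\coloneqq\rho_k^{\omega_j}. \]
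Choose $b$ so small that each $\omega_j$ tames $J$, and that $\rho_{jk}\geq0$ and $|\rho_{jk}-\rho_k|<\varepsilon$ wherever $\rho_k$ is finite. This is possible by Lemma \ref{lem:moment}(i).
\end{con}

Let $x\in F=\pi^{-1}(\delta)$ with $\rho_k(x)$ finite. The map $\pi$ sends the disk $\{\zeta x\}$ in $V_k$ isomorphically onto $\ID_\delta$. So this disk meets $D$ once, positively, at a point that lies only on $D_k$. Hence
\begin{equation}\label{eq:shift}
\rho_{jj}=\rho_j-b\quad\text{and}\quad\rho_{jk}=\rho_k\ \text{ for }k\neq j\qquad\text{on }F.
\end{equation}

\subsection{The partition of unity}

Let $\chi:\IR\to[0,1]$ be smooth, equal to one on $(-\infty,0]$, and equal to zero on $[b/2,\infty)$. Define functions on $\pi^{-1}(\partial\ID_\delta)$ by
\[ g_j\coloneqq\prod_{k\neq j}\chi(\rho_j-\rho_k) \]
where $\rho_j<2\varepsilon$, and by $g_j\coloneqq0$ elsewhere. Since $\min_k\rho_k<\varepsilon$, the function $g_j$ vanishes where $\rho_j\geq3\varepsilon/2$. Also, a factor with $\rho_k\geq2\varepsilon$ equals one. So $g_j$ is locally a smooth function of the finite differences $\rho_k-\rho_l$. It equals one where $\rho_j$ is minimal. So we may set
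\[ f_j\coloneqq\frac{g_j}{g_1+\dots+g_N}\Big|_F. \]
By Lemma \ref{lem:moment}, these functions are $\phi$-invariant and Poisson commute. This proves Lemma \ref{lem:geometry}(i).

\subsection{Trivializing the caps}

Fix $j$, and use the connection defined by $\omega_j$. Let $D^\circ$ be the smooth locus of $D$. Parallel transport from $D^\circ$ along rays gives an open embedding over $\ID_\delta$,
\[ \Theta:\ID_\delta\times D^\circ\to\pi^{-1}(\ID_\delta). \]

\begin{lem}\label{lem:image}
The support of $f_j$ lies in the image of $\Theta$.
\end{lem}

\begin{proof}
Consider
\[ Z\coloneqq\{x\in\pi^{-1}(\ID_\delta):\rho_{jj}(x)+b/2\leq\rho_{jk}(x)\text{ for all }k\neq j\}. \]
On $\supp f_j$ we have $\rho_j\leq\rho_k+b/2$ for all $k$. So $\supp f_j\subset Z$, by \eqref{eq:shift}.

On $Z$, we have $\rho_{jj}=\min_k\rho_{jk}<2\varepsilon$. So near $Z$ the inequality with index $k$ holds automatically wherever $\rho_k>4\varepsilon$. The remaining inequalities are closed conditions on smooth differences. So $Z$ is compact. By Lemma \ref{lem:moment}(ii), the set of times at which a horizontal path lies in $Z$ is both open and closed.

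At a critical point of $\pi$, two of the non-negative functions $\rho_{jk}$ vanish. So $Z$ contains no critical point. Thus the horizontal lift of the ray from $\delta$ to $0$ that starts in $\supp f_j$ stays in a compact set of regular points. It therefore extends to a point of $D^\circ$.
\end{proof}

We prove Lemma \ref{lem:geometry}(ii).

\begin{proof}
Use polar coordinates $(r,\theta)$ on $\ID_\delta$. In the trivialization $\Theta$, the field $\partial_r$ is horizontal. So $\iota_{\partial_r}\Theta^*\omega_j=Rr\,d\theta$, where the smooth function $R>0$ is the curvature. The homotopy formula gives
\[ \Theta^*\omega_j=\omega_j|_{D^\circ}+d(K\,d\theta),\qquad K\coloneqq\int_0^rRr\,dr, \]
and $K\,d\theta$ is a smooth $1$-form. By Lemma \ref{lem:image}, $\supp f_j$ corresponds to a compact subset of $D^\circ$. Choose $\zeta:D^\circ\to[0,1]$ with compact support that equals one on a neighborhood $W$ of this subset. Define
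\[ \Omega\coloneqq\omega_j-d(\zeta K\,d\theta), \]
where the second term is extended by zero outside the image of $\Theta$.

The form $\Omega$ agrees with $\omega_j$ on the fibres and near the critical points. The field $\partial_r$ is still horizontal, and the curvature on the image of $\Theta$ is $(1-\zeta)R\geq0$. On $\ID_\delta\times W$, the form $\Omega$ is pulled back from $W$. So the pull-back in Construction \ref{con:cap} turns $\Omega$ into a cap that is trivial over the image of $W$ in $F$.

Finally, $\Omega-\omega_j$ is the differential of a $1$-form that vanishes on the fibres and near the critical points. On the boundary mapping torus, this $1$-form is $H\,dt$ for a function $H$. So linear interpolation joins the cap of $\Omega$ to the cap of $\omega_j$ followed by the continuation cylinder from $0$ to $H$. By Theorem \ref{thm:package}(ii), its class is $u_H\,s(\ID_\delta,\omega_j)$.
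\end{proof}

\end{document}
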